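\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\artanh}{artanh}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Optimal constants for the Minkowski inequality]{Optimal constants for the Minkowski inequality in negatively curved spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By deforming a convex body through its hulls with respect to umbilic surfaces, we show that the total mean curvature $\M$ and area $S$ of every convex surface in hyperbolic $3$-space satisfy $\M^2>16\pi S+\frac{\pi^2}{4}S^2$. Both coefficients are best possible. This determines, in hyperbolic space, a constant which Ghomi and Spruck had placed between $2$ and $\pi^2/4$. We also obtain the optimal coefficient of $S^2$, with a smaller linear term, in all Cartan-Hadamard $3$-manifolds of curvature at most $-1$, and the optimal lower bound for $\M/S$ in dimensions five and higher.
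\end{abstract}

\maketitle

\section{Introduction}

A \emph{Cartan-Hadamard manifold} $M$ is a complete simply connected Riemannian manifold whose sectional curvature $K$ is nonpositive. A \emph{convex body} in $M$ is a compact convex set with interior points, and its boundary $\Gamma$ is a \emph{convex hypersurface}. We write $|\Gamma|$ for the area of $\Gamma$. When $\Gamma$ is smooth, its \emph{total mean curvature} is $\M(\Gamma):=\int_\Gamma H$, where $H$ is the sum of the principal curvatures. In general $\M(\Gamma)$ is defined as a limit over outer parallel hypersurfaces \cite[Sec.~3]{GS}. Minkowski \cite{Mi} proved that $\M(\Gamma)^2\geq16\pi|\Gamma|$ in $\R^3$. If $M$ has dimension $3$ and $K\leq a<0$, one looks for the largest $\lambda$ such that
\begin{equation}\label{eq:lambda}
\M(\Gamma)\geq\sqrt{16\pi|\Gamma|-\lambda a|\Gamma|^2}
\end{equation}
for all convex surfaces. In the hyperbolic space $\HH^3(a)$ of curvature $a$, spheres give equality with $\lambda=4$, and Santal\'o \cite{Sa1} asked whether this value always works. It does for horospherically convex surfaces \cite{GWW}, but Naveira and Solanes found that it fails for large flat discs, see \cite[p.~109]{Na}. Ghomi and Spruck \cite[Thm.~1.1]{GS} proved \eqref{eq:lambda} with $\lambda=2$, and deduced from the discs that the optimal value lies between $2$ and $\pi^2/4$ \cite[Note~1.3]{GS}. Here we close this gap in hyperbolic space.

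\begin{theorem}\label{thm:main}
Every convex surface $\Gamma$ in $\HH^3(a)$, $a<0$, satisfies
\begin{equation}\label{eq:main}
\M(\Gamma)>\sqrt{16\pi|\Gamma|-\frac{\pi^2}{4}a|\Gamma|^2}.
\end{equation}
Neither $16\pi$ nor $\pi^2/4$ can be replaced by a larger constant.
\end{theorem}

The strongest earlier estimate that we know is due to Hong \cite{Ho1}. It adds to the radicand of Ghomi and Spruck the term $-2aS_0^2$, where $S_0$ is the area of a sphere in $\HH^3(a)$ which encloses the same volume as $\Gamma$. That inequality is exact for spheres, so it does not follow from \eqref{eq:main}. But the extra term vanishes with the volume, and as a bound in terms of area it again gives $\lambda=2$. Our second result shows that the coefficient $\pi^2/4$ persists when the curvature varies.

\begin{theorem}\label{thm:CH}
Every convex surface $\Gamma$ in a Cartan-Hadamard $3$-manifold with $K\leq a<0$ satisfies
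\begin{equation}\label{eq:CH}
\M(\Gamma)\geq\sqrt{\pi^3|\Gamma|-\frac{\pi^2}{4}a|\Gamma|^2}.
\end{equation}
In particular $\M(\Gamma)>\frac\pi2\sqrt{-a}\,|\Gamma|$, and the constant $\pi/2$ is best possible.
\end{theorem}

The linear estimate had been obtained with constant $1$ in $\HH^3(a)$ by Gallego and Solanes \cite{GaS}, and with constant $\sqrt2$ in \cite{GS}. Inequality \eqref{eq:CH} is stronger than that of \cite{GS} once $-a|\Gamma|>(16\pi-\pi^3)/(\pi^2/4-2)\simeq41.2$. We do not know whether $\pi^3$ may be raised to $16\pi$ in variable curvature. In Theorem \ref{thm:higher} we also find the best linear estimate in every dimension $n\geq5$.

The proofs in \cite{GS,Ho1} contract $\Gamma$ by harmonic mean curvature flow, and lose a factor of $\pi^2/8$ on flat discs through the Cauchy-Schwarz inequality. To prove Theorem \ref{thm:main} we move outward instead, through the hulls of $\Gamma$ with respect to umbilic surfaces of curvature $k\in(0,1)$. This expresses $\M(\Gamma)$ exactly in terms of the areas and volumes of the hulls, and the total mean curvature of their horospherically convex limit (Section \ref{sec:hulls}). The last quantity is controlled by a theorem of Ge, Wang, and Wu \cite{GWW}, and the others by a calibration (Section \ref{sec:calibration}). Theorem \ref{thm:CH} has an independent proof, by integration over pairs of points of $\Gamma$. It is in the spirit of Simon's proof of the Michael-Simon inequality for surfaces, see \cite{To}, and uses the symmetry of the measure on chords as in Croke \cite{Cr}. Integrals over chords are also central to recent work of Chen, Ghomi, and Wang \cite{CGW}.

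\begin{note}\label{note:sharp}
The claims of optimality come from known examples. Let $a=-1$. Spheres satisfy $\M^2=16\pi|\Gamma|+4|\Gamma|^2$, so small spheres show that $16\pi$ cannot be increased. As the outer parallel surfaces of a flat disc of radius $r$ collapse onto it, $|\Gamma|\to4\pi(\cosh r-1)$ and $\M\to2\pi^2\sinh r$ \cite[Note~1.3]{GS}. In the limit $\M^2=2\pi^3|\Gamma|+\frac{\pi^2}4|\Gamma|^2$, so large discs show that $\pi^2/4$ cannot be increased. The surfaces which minimize $\M$ for a given area are not known, and for some areas they are neither spheres nor discs \cite{Ho2}. Comparing \eqref{eq:main} with the better of these two examples shows, however, that the minimum exceeds our bound by less than $9\%$ for every area. The ratio tends to $1$ as the area tends to $0$ or $\infty$.
\end{note}

\section{Umbilic Hulls}\label{sec:hulls}

In this section we derive the formula for total mean curvature on which Theorem \ref{thm:main} rests. After rescaling, we assume for the rest of the paper that $a=-1$. For a convex body $C\subset\HH^3$, let $V(C)$ be its volume, $S(C):=|\partial C|$, and $\M(C):=\M(\partial C)$. Up to constant factors, $S(C)$ and $\M(C)-2V(C)$ are the measures of the lines and of the planes which meet $C$ \cite{Sa2}. Thus $V$, $S$, and $\M$ are monotone under inclusion and continuous in the Hausdorff metric. Along the outer parallel bodies of $C$ they satisfy the Steiner equations $V'=S$, $S'=\M$, $\M'=8\pi+4S$.

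We use the hyperboloid model $\HH^3\subset\R^{3,1}$, with the time coordinate listed first. For $0<k\leq1$, a point $p\in\HH^3$, and a unit vector $\nu\in T_p\HH^3$, the \emph{$k$-ball} with outward normal $\nu$ at $p$ is the convex set
\begin{equation}\label{eq:kball}
\{x:\langle x,w\rangle\leq k\}=\big\{x:\langle x,\nu\rangle\leq-k\big(\cosh d(x,p)-1\big)\big\},\qquad w:=\nu-kp.
\end{equation}
Its boundary has both principal curvatures equal to $k$. If $k=1$ it is a horoball. If $k<1$ it is the parallel set of a half-space at distance $\artanh k$, and every $w$ with $\langle w,w\rangle=1-k^2$ occurs. A convex body is \emph{$k$-convex} if it is an intersection of $k$-balls, cf.\ \cite{BGR}.

\begin{lemma}\label{lem:approx}
A $k$-convex body $C$ is a Hausdorff limit of smooth convex bodies which contain $C$ and have principal curvatures $\geq k$. If $k<1$, these curvatures may be taken $>k$.
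\end{lemma}

\begin{proof}
Let $\psi$ be the supremum of $0$ and of the functions $\langle\cdot,w\rangle$ which correspond to $k$-balls containing $C$. Then $C=\{\psi\leq k\}$, and $\psi<k$ in the interior of $C$. From these functions $\psi$ inherits the inequality $\psi''\geq\psi$ along unit speed geodesics, in the weak sense, and the bound $|\nabla\psi|^2\leq1-k^2+\psi^2$. Average $\psi$ over the isometry group against smooth probability densities which concentrate at the identity. This gives smooth functions $\psi_j\to\psi$ with $\nabla^2\psi_j\geq\psi_j$. On $\{\psi_j=k\}$ we have $|\nabla\psi_j|\leq1+o(1)$. There is no error term when $k=1$, since averaging preserves the bound $|\nabla\psi|\leq\psi$. So the bodies $\{\psi_j\leq k\}$ converge to $C$, and their principal curvatures are $\geq k-o(1)$, or $\geq1$ when $k=1$. Principal curvatures of outer parallel surfaces evolve by $\kappa'=1-\kappa^2$. Hence parallel bodies at suitable distances $o(1)$ have all the stated properties.
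\end{proof}

Fix $0<k<1$. For $(t,\omega)\in\R\times\Sph^2$, let $D(t,\omega)$ be the $k$-ball given by
$$
w=\sqrt{1-k^2}\,(\sinh t,\,\omega\cosh t).
$$
For each $x$ and $\omega$, the function $t\mapsto\langle x,w\rangle$ has negative derivative and ranges over $\R$. So it equals $k$ at a unique $t=h_x(\omega)$, which depends analytically on $(x,\omega)$. Then $h_C(\omega):=\max_{x\in C}h_x(\omega)$ is the least $t$ with $C\subset D(t,\omega)$. Set
\begin{align*}
W_k(C)&:=\int_{\Sph^2}\int_0^{h_C(\omega)}\cosh^2t\,dt\,d\omega,\\
Q_k(C)&:=\M(C)-2kS(C)-2(1-k^2)V(C).
\end{align*}
The next fact is a formula of Crofton type; see \cite{So} for the integral geometry of equidistant surfaces.

\begin{lemma}\label{lem:crofton}
Let $0<k<1$. A smooth convex body with principal curvatures $>k$ is $k$-convex. Furthermore, $Q_k-2(1-k^2)W_k$ takes the same value on all $k$-convex bodies.
\end{lemma}

\begin{proof}
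In the coordinates $(t,\omega)$, the de Sitter space of unit spacelike vectors has volume form $d\beta$, where $\beta:=(\int_0^t\cosh^2)\,d\omega$. For a smooth embedded sphere $\Gamma$ with position vector $x$, outward normal $\nu$, and shape operator $A$, let $\Phi:=(\nu-kx)/\sqrt{1-k^2}$. This maps $\Gamma$ to de Sitter space, and $d\Phi=(A-k)/\sqrt{1-k^2}$. The tangent space at $\Phi$ is the orthogonal sum of $T_x\Gamma$ and the line spanned by the future unit vector $n:=(x-k\nu)/\sqrt{1-k^2}$. Under a variation $\dot x=\eta\nu$ we have $\dot\nu=\eta x-\nabla\eta$, so $\dot\Phi=\eta n$ modulo $T_x\Gamma$. Therefore
$$
\frac{d}{ds}\int_\Gamma\Phi^*\beta=\frac1{1-k^2}\int_\Gamma\det(A-k)\,\eta,
$$
where $s$ is the parameter of the variation. The first variations of $\M$, $S$, and $V$ give
$$
\frac{d}{ds}Q_k=\int_\Gamma\big(2\det A+2-2kH-2(1-k^2)\big)\eta=2\int_\Gamma\det(A-k)\,\eta.
$$
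Since smooth convex surfaces are isotopic to one another, $Q_k-2(1-k^2)\int_\Gamma\Phi^*\beta$ is the same for all of them.

Suppose now that $\Gamma=\partial C$ and $A>k$. Then $\Phi$ is a spacelike immersion, and so is transversal to the timelike curves $\omega=\text{const}$. Hence $\omega\circ\Phi\colon\Gamma\to\Sph^2$ is an orientation preserving local diffeomorphism, and thus a diffeomorphism. The boundary of $D(h_C(\omega),\omega)$ touches $\Gamma$ at some point, where $\Phi=(h_C(\omega),\omega)$. It follows that $\Phi(\Gamma)$ is the graph of $h_C$. So $\int_\Gamma\Phi^*\beta=W_k(C)$, and the tangent $k$-ball at every point of $\Gamma$ contains $C$, which shows that $C$ is $k$-convex. Lemma \ref{lem:approx} and continuity of $Q_k$ and $W_k$ finish the argument.
\end{proof}

Now let $\Omega\subset\HH^3$ be a convex polytope with interior points. For $0<k<1$, its \emph{$k$-hull} $\Omega_k$ is the intersection of all $k$-balls which contain it. We put $\Omega_0:=\Omega$. By the last two lemmas, $\Omega_k$ increases with $k$ and stays inside any geodesic ball containing $\Omega$. So it converges to a convex body $\Omega_1$ as $k\to1$. Limits of supporting $k$-balls provide a supporting horoball at each point of $\partial\Omega_1$; hence $\Omega_1$ is $1$-convex. Write $V_k$, $S_k$, $\M_k$ for the values of $V$, $S$, $\M$ on $\Omega_k$.

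\begin{lemma}\label{lem:identity}
For every convex polytope $\Omega$,
\begin{equation}\label{eq:identity}
\M(\Omega)=\M_1-2S_1+2\int_0^1\big(S_k-2k(V_k-V_0)\big)\,dk.
\end{equation}
\end{lemma}

\begin{proof}
Let $0\leq k<l<1$. We first note that $\Omega_l$ lies within distance $\artanh l-\artanh k$ of $\Omega_k$. For $k=0$ this holds because the parallel body of $\Omega$ at that distance is an intersection of $l$-balls. For $k>0$, the parallel bodies at that distance of the approximations to $\Omega_k$ in Lemma \ref{lem:approx} have principal curvatures $>l$, and so contain $\Omega_l$. By monotonicity and the Steiner equations, $V_k$, $S_k$, $\M_k$ are therefore locally Lipschitz on $[0,1)$.

Fix $k\in(0,1)$, and let $h$ refer to $k$-balls as above. Then $h_{\Omega_k}=h_\Omega$, and $0\leq h_{\Omega_l}-h_\Omega\leq\text{const}\cdot(l-k)$ as $l\to k^+$. For distinct vertices $p$, $q$ of $\Omega$, the analytic functions $h_p$, $h_q$ are not identical. So for almost every $\omega$ the boundary of $D:=D(h_\Omega(\omega),\omega)$ contains exactly one vertex $p$. By \eqref{eq:kball}, the $l$-ball with the same normal as $D$ at $p$ lies in $D$, and it still contains the other vertices when $l$ is close to $k$. Then $\Omega_l\subset D$, that is, $h_{\Omega_l}(\omega)=h_\Omega(\omega)$. Dominated convergence now gives $W_k(\Omega_l)-W_k(\Omega_k)=o(l-k)$. Since $\Omega_l$ is $k$-convex, Lemma \ref{lem:crofton} yields
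$$
\M_k'=2kS_k'+2(1-k^2)V_k'
$$
for almost every $k$. Thus $\M_k-2kS_k-2(1-k^2)(V_k-V_0)$ has derivative $-2S_k+4k(V_k-V_0)$, and integration gives \eqref{eq:identity}.
\end{proof}

Let $o$ and $R$ be the center and radius of the smallest geodesic ball containing $\Omega$, and set
$$
y:=\frac1{\cosh R}\in(0,1).
$$
Minimality of that ball implies that $o\in\Omega$, and that for each $\omega\in T_o\HH^3$ there is a point $q\in\Omega$ with $d(o,q)=R$ and $\langle q,\omega\rangle\geq0$. This forces the hulls to be thick near $o$:

\begin{lemma}\label{lem:ball}
If $0<k<1$, $\rho\geq 0$, and $k\cosh\rho-\sinh\rho\geq y$, then $\Omega_k$ contains the ball of radius $\rho$ about $o$.
\end{lemma}

\begin{proof}
Consider a $k$-ball containing $\Omega$, whose boundary is at distance $d$ from $o$. Its outward normal at the nearest point $p$ is tangent to a geodesic which leaves $o$ in some unit direction $\omega$. Then
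$$
w=\nu-kp=(\sinh d-k\cosh d)\,o+(\cosh d-k\sinh d)\,\omega.
$$
With $q$ as above, $1\geq k\geq\langle q,w\rangle\geq(k\cosh d-\sinh d)\cosh R$. Since $k\cosh d-\sinh d$ is strictly decreasing in $d$, we get $d\geq\rho$.
\end{proof}

Letting $k\to1$, we see that $\Omega_1$ contains a ball of radius $\log(1/y)$, whose boundary has area
$$
S_*:=\pi(1/y-y)^2.
$$
Ge, Wang, and Wu \cite[Thm.~6.1]{GWW} showed that a smooth convex surface in $\HH^3$ with principal curvatures $\geq1$ satisfies $\M\geq F(S)$, where
$$
F(s):=\sqrt{16\pi s+4s^2}.
$$
By Lemma \ref{lem:approx} this applies to $\Omega_1$. The function $g(s):=F(s)-2s$ is increasing, since $g(4\pi\sinh^2\rho)=4\pi(1-e^{-2\rho})$. We conclude that
\begin{equation}\label{eq:horo}
\M_1-2S_1\geq g\big(\max\{S(\Omega),S_*\}\big)\geq g(S_*)=4\pi(1-y^2).
\end{equation}

\section{Exterior Calibration}\label{sec:calibration}

Next we bound the integral in \eqref{eq:identity} from below. Let $\Omega$, $o$, and $y$ be as above, and $\Gamma:=\partial\Omega$. We pass to the Klein model in the unit ball $B\subset\R^3$, with $o$ at the origin, where $\Omega$ is a Euclidean polytope. A dot denotes the Euclidean inner product, and $\dv_0$, $dA_0$ denote Euclidean divergence and area. Let $r:=|x|$ and $u:=\sqrt{1-r^2}$. Thus $r=\tanh\rho$ and $u=1/\cosh\rho$, where $\rho$ is the distance from $o$. The hyperbolic metric, volume element, and divergence are
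$$
\frac{|dx|^2}{u^2}+\frac{(x\cdot dx)^2}{u^4},\qquad dV=\frac{dx}{u^4},\qquad\dv Y=\dv_0Y+\frac{4\,x\cdot Y}{u^2}.
$$
On $B\setminus\Omega$ let $\omega$ be the Euclidean gradient of the Euclidean distance from $\Omega$. It extends to the faces of $\Gamma$ as their outward unit normal. Set
$$
z:=x\cdot\omega,\qquad\sigma:=\frac{1-r^2}{1-z^2}.
$$
Since $o\in\Omega$, we have $0\leq z\leq r$, and so $u^2\leq\sigma\leq1$. The hyperbolic area element of a face is $dA=\sqrt{1-z^2}\,u^{-3}dA_0$. Consequently
\begin{equation}\label{eq:area}
\sigma\,dA\geq\frac{dA_0}{u}.
\end{equation}

The field $\omega$ is locally Lipschitz. Almost everywhere its derivative $L$ is symmetric and positive semidefinite, with $L\omega=0$. Let $\ell_1,\ell_2\geq0$ be the diagonal entries of $L$ in an orthonormal basis of $\omega^\perp$ whose first vector is parallel to $x-z\omega$. The gradient of $z$ is $\omega+Lx$. So if $\alpha$, $\beta$ are functions of $(r,z)$, then the divergence of $\alpha\omega+\beta x$, in either metric, equals its value computed with $\omega$ held constant, plus
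\begin{equation}\label{eq:extra}
\big(\alpha+(r^2-z^2)\,\partial_z\beta\big)\,\ell_1+\alpha\,\ell_2 .
\end{equation}
We will apply this rule to two vector fields, and compare the results by means of
$$
\Lambda:=\frac{z\ell_1+r\ell_2}{r+z}\geq0.
$$

\begin{lemma}\label{lem:X}
For $0<k<1$, let $N:=\sqrt{\sigma(1-k^2+k^2\sigma)}$ and
$$
X_k:=k\sigma\,(x-z\omega)+N\,(\omega-zx).
$$
In the hyperbolic metric, $X_k$ has unit length, its outward normal component on the faces of $\Gamma$ is $\sqrt{1-k^2+k^2\sigma}$, and $\dv X_k\geq2k$. Furthermore, $\dv X_k\geq2k+u^2\Lambda$ wherever $r\leq k$.
\end{lemma}

\begin{proof}
In the hyperbolic metric $P:=x-z\omega$ and $T:=\omega-zx$ have squared lengths $(1-\sigma)/\sigma^2$ and $1/\sigma$. Also $T$ is orthogonal to the Euclidean plane $\omega^\perp$, which contains $P$. This gives the first two claims. When $\omega$ is held constant,
$$
\dv T=0,\qquad T\sigma=0,\qquad\dv P=2+\frac{4(1-\sigma)}{\sigma},\qquad P\sigma=-2(1-\sigma),
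$$
and so $\dv X_k=2k$ in that case. In general $X_k=\alpha\omega+\beta x$ with $\alpha=N-kz\sigma$ and $\beta=k\sigma-zN$. Using
$$
r^2-z^2=(1-\sigma)(1-z^2),\qquad\partial_z\sigma=\frac{2z\sigma}{1-z^2},\qquad2\sigma\frac{dN}{d\sigma}=N+\frac{k^2\sigma^2}N,
$$
we find $(r^2-z^2)\partial_z\beta=-(1-\sigma)\alpha^2/N$. Hence, by \eqref{eq:extra},
$$
\dv X_k=2k+\gamma\ell_1+\alpha\ell_2,\qquad\gamma:=\sigma\Big(\alpha+(1-\sigma)kz\frac\alpha N\Big).
$$
Since $N^2=\sigma^2+(1-k^2)\sigma(1-\sigma)$, we have $N\geq\sigma$. Thus $\alpha/N\geq1-z$, and
\begin{equation}\label{eq:alpha}
\alpha\geq(N-\sigma)+\sigma(1-z),\qquad\sigma(1-z)=\frac{u^2}{1+z}\geq\frac{u^2r}{r+z}.
\end{equation}
In particular $\alpha,\gamma\geq0$, and $\alpha$ has the required lower bound.

Now suppose that $r\leq k$. Then $1-k^2\leq u^2\leq\sigma$, so $N\leq2\sigma$, and
$$
N-\sigma=\frac{(1-k^2)\sigma(1-\sigma)}{N+\sigma}\geq\frac{(1-k)(1-\sigma)}3\geq(1-k)(1-\sigma)z(1-z).
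$$
It follows that $\gamma\geq\sigma(1-z)\big(\sigma+(1-\sigma)z\big)$. Finally
$$
\sigma+(1-\sigma)z=1-\frac{r^2-z^2}{1+z}\geq1-(r-z)\geq\frac zr.
$$
With \eqref{eq:alpha} this gives $\gamma\geq u^2z/(r+z)$, as needed.
\end{proof}

The second field shows that $\Lambda$ must be large on average unless $\Gamma$ has much area near $o$. Let $\tau$ be a constant with either $\tau=0$ or $0<\tau<1-2y$, and set
$$
\phi(r):=\frac1u\min\big\{(u-2y)_+,\,\tau\big\},\qquad c_\tau:=\tau(1-2y)-\frac{\tau^2}2.
$$

\begin{lemma}\label{lem:Z}
We have
$$
\int_{B\setminus\Omega}\phi\,\Lambda\,dx\geq4\pi c_\tau-\tau\int_\Gamma\sigma\,dA.
$$
\end{lemma}

\begin{proof}
The field
$$
Z:=\frac{\phi}{r+z}\Big(r\omega-\frac zr\,x\Big)
$$
is bounded, vanishes near $\partial B$, and is tangent to the spheres centered at $o$. With $\omega$ held constant its Euclidean divergence is $-\phi/r$. So \eqref{eq:extra} gives $\dv_0Z=\phi\Lambda-\phi/r$. Also $Z\cdot\omega=\phi(1-z/r)$. We apply the divergence theorem outside the Euclidean $\epsilon$-neighborhood of $\Omega$, and let $\epsilon\to0$. The parts of the boundary which lie over the edges and vertices of $\Omega$ have vanishing area in the limit. Thus
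$$
\int_{B\setminus\Omega}\phi\Lambda\,dx=\int_B\frac\phi r\,dx-\int_\Omega\frac\phi r\,dx-\int_\Gamma\phi\Big(1-\frac zr\Big)dA_0.
$$
Since $r\,dr=-u\,du$, the first term on the right is $4\pi\int_0^1\min\{(u-2y)_+,\tau\}\,du=4\pi c_\tau$. Next, $\phi\leq\tau/u$, and $\tau/u$ is nondecreasing in $r$. So in polar coordinates
$$
\int_\Omega\frac\phi r\,dx=\int_\Gamma\frac z{r^3}\Big(\int_0^r\phi(t)\,t\,dt\Big)dA_0\leq\int_\Gamma\frac zr\,\frac\tau u\,dA_0.
$$
The two subtracted terms therefore add up to at most $\tau\int_\Gamma dA_0/u$, and \eqref{eq:area} completes the proof.
\end{proof}

We also need to know the size of $\sigma$ on average.

\begin{lemma}\label{lem:average}
We have $\int_\Gamma\sigma\,dA\geq y|\Gamma|$.
\end{lemma}

\begin{proof}
Here all operations are hyperbolic. Let $c:=\cosh\rho=1/u$, so that $1\leq c\leq1/y$ on $\Gamma$. On each face, $\Delta_\Gamma c=2c$ and $|\nabla^\Gamma c|^2=c^2(1-\sigma)$. Put $\psi(c):=(1/c-y)/(1+c)\geq0$. Then
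$$
\dv_\Gamma\big(\psi\nabla^\Gamma c\big)=2c\psi+c^2(1-\sigma)\psi'.
$$
For fixed $c$ the right side is affine in $\sigma\in[c^{-2},1]$. At $\sigma=c^{-2}$ it equals $((c^2-1)\psi)'=c^{-2}-y$, and at $\sigma=1$ it equals $2(1-yc)/(1+c)\leq1-y$. So it is at most $\sigma-y$. On the other hand, its integral over $\Gamma$ is the sum over the edges of $\int\psi\langle\nabla c,n_1+n_2\rangle$, where $n_1$, $n_2$ are the outward conormals of the two adjacent faces. By convexity, $n_1+n_2$ is a positive multiple of the sum of the outward normals of those faces. Since $o\in\Omega$, each of these integrals is nonnegative.
\end{proof}

\section{The Optimal Constant}\label{sec:optimal}

We now combine the last two sections to obtain two estimates which involve the circumradius. Theorem \ref{thm:main} will follow by eliminating it. Set $\delta:=2-\pi/2\simeq0.4292$.

\begin{lemma}\label{lem:bonnesen}
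Let $\Omega\subset\HH^3$ be a convex body with circumradius $R$, area $S$, and total mean curvature $\M$. Let $y=1/\cosh R$ and $v:=1-y$. If $\tau=0$, or $0<\tau<\min\{\delta,1-2y\}$, then
\begin{equation}\label{eq:large}
\M\geq\Big(\frac\pi2+(\delta-\tau)y\Big)S+4\pi\big(1-y^2+c_\tau\big).
\end{equation}
Furthermore,
\begin{equation}\label{eq:small}
\M\geq\mu S+g\big(\max\{S,S_*\}\big),\qquad\text{where}\quad\mu:=2-\frac v3-\frac{v^2}5.
\end{equation}
\end{lemma}

\begin{proof}
By continuity we may assume that $\Omega$ is a polytope. Apply the divergence theorem to $X_k$ between the Euclidean $\epsilon$-neighborhoods of $\Omega$ and $\Omega_k$, and let $\epsilon\to0$. By Lemma \ref{lem:X},
\begin{equation}\label{eq:flux}
S_k-2k(V_k-V_0)\geq\int_\Gamma\sqrt{1-k^2+k^2\sigma}\,dA+\int_{\Omega_k\setminus\Omega}(\dv X_k-2k)\,dV.
\end{equation}
By Lemma \ref{lem:ball}, a point $x$ belongs to $\Omega_k$ whenever $r+yu\leq k<1$. For these $k$ we have $\dv X_k-2k\geq u^2\Lambda$ at $x$. Since $2(1-r)\geq u^2$, it follows that
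$$
2\int_0^1\!\int_{\Omega_k\setminus\Omega}(\dv X_k-2k)\,dV\,dk\geq\int_{B\setminus\Omega}\frac{2(1-r-yu)_+}{u^2}\,\Lambda\,dx\geq\int_{B\setminus\Omega}\phi\Lambda\,dx.
$$
Now \eqref{eq:identity}, \eqref{eq:horo}, \eqref{eq:flux}, and Lemma \ref{lem:Z} yield
\begin{equation}\label{eq:master}
\M\geq\int_\Gamma\big(\Xi(\sigma)-\tau\sigma\big)dA+4\pi c_\tau+g\big(\max\{S,S_*\}\big),
\end{equation}
where
$$
\Xi(\sigma):=2\int_0^1\sqrt{1-k^2+k^2\sigma}\,dk.
$$
The function $\Xi$ is concave, with $\Xi(0)=\pi/2$ and $\Xi(1)=2$. So $\Xi(\sigma)\geq\pi/2+\delta\sigma$, and Lemma \ref{lem:average} gives \eqref{eq:large}.

Next let $s:=1-\sigma$. By the binomial series, $\Xi=2-s/3-\sum_{j\geq2}b_js^j$ with $b_j>0$, and setting $s=1$ shows that $\sum b_j=\delta-1/3<1/10$. On $\Gamma$ we have $s\leq1-y^2\leq2v$. Hence $\Xi\geq2-(1/3+v/5)s$. By Lemma \ref{lem:average}, $\int_\Gamma s\,dA\leq vS$. So \eqref{eq:master} with $\tau=0$ gives \eqref{eq:small}.
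\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Optimality was shown in Note \ref{note:sharp}. We keep the notation of Lemma \ref{lem:bonnesen}, and have to prove that $\M>f(S)$, where $f(s):=\sqrt{16\pi s+\pi^2s^2/4}$.

Suppose first that $y\leq0.45$. Write \eqref{eq:large} as $\M\geq(\pi/2+\epsilon)S+4\pi b$, where $\epsilon:=(\delta-\tau)y$ and $b:=1-y^2+c_\tau$. Squaring, and using the inequality of arithmetic and geometric means, we get
$$
\M^2-\frac{\pi^2}4S^2\geq\pi\epsilon S^2+(4\pi b)^2+8\pi b\Big(\frac\pi2+\epsilon\Big)S\geq8\pi b\Big(\frac\pi2+\epsilon+\sqrt{\pi\epsilon}\Big)S.
$$
So it is enough to check that $b\,(\pi/2+\epsilon+\sqrt{\pi\epsilon})>2$. We take $\tau=1/3$ if $y\leq1/6$, and $\tau=0$ otherwise. The product in question is then at least
\begin{align*}
\Big(\frac{23}{18}-\frac{2y}3-y^2\Big)\big(1.57+0.54\sqrt y\big)&\qquad\text{on }[0,1/6],\\
(1-y^2)\big(1.57+0.42\,y+1.16\sqrt y\big)&\qquad\text{on }[1/6,0.45].
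\end{align*}
Each expression is a product of two positive concave functions. So it is log-concave, and attains its minimum at an endpoint. The endpoint values exceed $2.006$ and $2.03$ in the first line, and $2.05$ and $2.02$ in the second. This settles the case $y\leq0.45$.

Suppose now that $y\geq0.45$, so that $v\leq0.55$ and $y/(1+y^2)\geq1/3$. For $s\geq S_*$ we have $F(s)/s\leq F(S_*)/S_*=2(1+y^2)/(1-y^2)$. Therefore
\begin{align*}
\frac{F(s)-f(s)}s>\Big(4-\frac{\pi^2}4\Big)\frac{s}{2F(s)}&\geq0.38\,\frac{1-y^2}{1+y^2}=0.38\,v\Big(1+\frac{yv}{1+y^2}\Big)\\
&\geq0.38\,v\Big(1+\frac v3\Big)\geq\frac v3+\frac{v^2}5=2-\mu.
\end{align*}
In other words,
\begin{equation}\label{eq:above}
\mu s+g(s)>f(s)\qquad\text{for all }s\geq S_*.
\end{equation}
If $S\geq S_*$, we are done by \eqref{eq:small}. To treat $S<S_*$, note that $f(S_*)\leq F(S_*)\leq2\pi/y^2$. Hence on $(0,S_*]$
$$
(f')^2=\frac{\pi^2}4+\frac{64\pi^2}{f^2}\geq\frac{\pi^2}4+16y^4>\mu^2.
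$$
The last inequality holds at $y=0.45$, where its sides are $3.12\ldots$ and $3.08\ldots$. It persists for larger $y$, because the derivative of the left side exceeds $5$ while that of the right side is less than $3$. So $f(s)-\mu s$ increases on $[0,S_*]$. By \eqref{eq:above} and \eqref{eq:small},
$$
f(S)-\mu S\leq f(S_*)-\mu S_*<g(S_*)\leq\M-\mu S,
$$
which completes the proof.
\end{proof}

\section{Variable Curvature}\label{sec:CH}

In this section we prove Theorem \ref{thm:CH}. The main computation works in every dimension. Let $\Gamma$ be a smooth hypersurface with positive definite second fundamental form $A$, bounding a convex body in a Cartan-Hadamard $n$-manifold with $K\leq-1$. Fix $p\in\Gamma$, and let $\rho$ be the distance from $p$. On $\Gamma\setminus\{p\}$, let $\theta\in[0,\pi/2)$ be the angle between $\nabla\rho$ and the outward normal $\nu$. Since $\theta/\sin\theta$ is a smooth function of $\cos\theta$, the tangent field
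$$
Y:=\frac{\theta}{\sin\theta}\nabla^\Gamma\rho
$$
is smooth on $\Gamma\setminus\{p\}$. Its length is $\theta$.

\begin{lemma}\label{lem:Y}
Let $\chi_n(\theta):=\cos\theta+(n-2)\theta/\sin\theta$. Then $\dv_\Gamma Y\geq\chi_n(\theta)\coth\rho-H$. Consequently
\begin{equation}\label{eq:onepoint}
\M(\Gamma)\geq\int_\Gamma\chi_n(\theta)\coth\rho.
\end{equation}
\end{lemma}

\begin{proof}
By Hessian comparison, $\nabla^2\rho\geq\coth\rho$ on unit vectors orthogonal to $\nabla\rho$. Where $\theta=0$ we have $\dv_\Gamma Y=\Delta_\Gamma\rho\geq(n-1)\coth\rho-H$, as claimed. Elsewhere write $\nabla\rho=\cos\theta\,\nu+\sin\theta\,e$, so that $Y=\theta e$. Complete $e$ to an orthonormal basis $e,e_1,\dots,e_{n-2}$ of the tangent space of $\Gamma$. The vectors $e_i$ and $\xi:=\cos\theta\,e-\sin\theta\,\nu$ are orthogonal to $\nabla\rho$. Differentiating $\cos\theta=\langle\nabla\rho,\nu\rangle$ and $\sin\theta\,e=\nabla\rho-\cos\theta\,\nu$ gives
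\begin{align*}
e(\theta)&=\cos\theta\,\nabla^2\rho(\xi,\xi)-A(e,e),\\
\theta\dv_\Gamma e&=\sum_i\Big(\frac\theta{\sin\theta}\nabla^2\rho(e_i,e_i)-\theta\cot\theta\,A(e_i,e_i)\Big).
\end{align*}
Adding these, and using $\theta\cot\theta\leq1$ and $A\geq0$, proves the first claim. As $Y$ is bounded, its flux through small spheres about $p$ tends to zero, and \eqref{eq:onepoint} follows by integration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CH}]
Every convex hypersurface is a limit of smooth strictly convex ones, with convergence of area and total mean curvature \cite[Sec.~3]{GS}. So we may take $\Gamma$ as above, with $n=3$. Let $\chi:=\chi_3$. Then $\chi'=\cos\theta\,(\sin\theta\cos\theta-\theta)/\sin^2\theta\leq0$, and so $\chi\geq\chi(\pi/2)=\pi/2$. Multiplying \eqref{eq:onepoint} by $H(p)$ and integrating over $p$, we obtain
\begin{equation}\label{eq:double}
\M(\Gamma)^2\geq\frac\pi2\,I,\qquad I:=\iint_{\Gamma\times\Gamma}H(p)\coth d(p,q).
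\end{equation}
To estimate $I$, set $w(\theta):=1+\theta\cot\theta$, and note that $\chi-\theta\sin\theta=w\cos\theta$. By Lemma \ref{lem:Y},
$$
\dv_\Gamma(\coth\rho\;Y)+H\coth\rho\geq\chi\coth^2\rho-\frac{\theta\sin\theta}{\sinh^2\rho}\geq\frac\pi2+\frac{w(\theta)\cos\theta}{\sinh^2\rho}.
$$
Since $\theta\to\pi/2$ at $p$, the integral of the divergence over $\{\rho>\epsilon\}$ tends to $-2\pi\cdot\pi/2=-\pi^2$ as $\epsilon\to0$. Thus
$$
\int_\Gamma H\coth\rho\geq\frac\pi2|\Gamma|+\pi^2+\int_\Gamma\frac{w(\theta)\cos\theta}{\sinh^2\rho}.
$$
Let $\alpha,\beta\in[0,\pi/2)$ be the angles which the chord $pq$ makes with the normal lines of $\Gamma$ at $p$ and $q$ respectively. Integrating over $p$ gives
\begin{equation}\label{eq:I}
I\geq\frac\pi2|\Gamma|^2+\pi^2|\Gamma|+\iint_{\Gamma\times\Gamma}\frac{w(\beta)\cos\beta}{\sinh^2d(p,q)}.
\end{equation}
Let $J(p,q)$ be the volume density at $q$ in polar coordinates about $p$. It is symmetric in $p$ and $q$, and $J\geq\sinh^2d(p,q)$ by Rauch comparison. So $dm:=J^{-1}\cos\alpha\cos\beta\,dp\,dq$ is a symmetric measure, and the last integral is at least $\int w(\beta)\sec\alpha\,dm$. Since $w$ decreases and $\sec$ increases,
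$$
w(\beta)\sec\alpha+w(\alpha)\sec\beta\geq w(\alpha)\sec\alpha+w(\beta)\sec\beta.
$$
For fixed $p$, the measure $J^{-1}\cos\beta\,dq$ is the solid angle on the hemisphere of inward directions at $p$. Hence
$$
\int w(\beta)\sec\alpha\,dm\geq\int w(\alpha)\sec\alpha\,dm=2\pi|\Gamma|\int_0^{\pi/2}(\sin\alpha+\alpha\cos\alpha)\,d\alpha=\pi^2|\Gamma|.
$$
So \eqref{eq:I} yields $I\geq\frac\pi2|\Gamma|^2+2\pi^2|\Gamma|$, and \eqref{eq:double} gives \eqref{eq:CH}. The discs of Note \ref{note:sharp} show that $\pi/2$ is optimal.
\end{proof}

\section{Higher Dimensions}\label{sec:higher}

Gallego and Solanes \cite{GaS} proved that $\M(\Gamma)>(n-2)\sqrt{-a}\,|\Gamma|$ for convex hypersurfaces of $\HH^n(a)$. We have seen that for $n=3$ the best constant is approached by flat discs. For $n\geq5$ it is approached by spheres.

\begin{theorem}\label{thm:higher}
Let $\Gamma$ be a convex hypersurface in a Cartan-Hadamard $n$-manifold with $K\leq a<0$ and $n\geq5$. Then
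$$
\M(\Gamma)>(n-1)\sqrt{-a}\,|\Gamma|,
$$
and the constant $n-1$ is best possible.
\end{theorem}

\begin{proof}
Again let $a=-1$. Since $\cos\theta\geq1-\theta^2/2$ and $\theta/\sin\theta\geq1+\theta^2/6$, we have $\chi_n\geq n-1+(n-5)\theta^2/6\geq n-1$. So \eqref{eq:onepoint} gives $\M(\Gamma)\geq(n-1)\coth(\operatorname{diam}\Gamma)\,|\Gamma|$ when $\Gamma$ is smooth and strictly convex, and then for all convex $\Gamma$ by approximation. For a sphere of radius $r$ in $\HH^n$, the ratio $\M(\Gamma)/|\Gamma|$ equals $(n-1)\coth r$, which tends to $n-1$ as $r\to\infty$.
\end{proof}

\end{document}
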